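\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sH}{{\sf H}}
\newcommand{\sF}{{\sf F}}
\newcommand{\sJ}{{\sf J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pE}{p_{\rm E}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Subgraph and fractional expectation thresholds]{Equivalence of the subgraph and the fractional expectation thresholds for all graphs}
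\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The threshold for an Erd\H{o}s-R\'enyi graph to contain a given graph $\sH$ has two first moment lower bounds, the subgraph expectation threshold $\pE(\sH)$ and the fractional expectation threshold $\pE^*(\sH)$. Dubroff, Kahn, and Park conjectured that their ratio is bounded by a universal constant, which strengthens the second Kahn-Kalai conjecture. They bounded the ratio by $O(\log^2 n)$, and the recent proof of the second Kahn-Kalai conjecture lowers this to one logarithm. We prove their conjecture for \emph{all} graphs. More generally, for \emph{any} family of sets invariant under \emph{any} permutation group, we show that a fractional cover can be rounded to an \emph{invariant} cover while losing only a universal factor in the density.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\G(n,p)$ be the Erd\H{o}s-R\'enyi graph and let $\sH$ be a nonempty subgraph of $K_n$, whose size may grow with $n$. A basic problem is to locate the threshold $p_c(\sH)$, the density at which $\G(n,p)$ contains a copy of $\sH$ with probability $1/2$. Kahn and Kalai \cite{KK} proposed that, up to a logarithm, $p_c(\sH)$ is the least density at which no subgraph of $\sH$ has a small expected count. This \emph{second Kahn-Kalai conjecture} was recently proved in \cite{OAI}.

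There is a better first moment bound. If $\G(n,p)$ contains $\sH$, then it contains at least as many copies of each graph $\sF$ as $\sH$ does. Dubroff, Kahn, and Park \cite{DKP1,DKP2} conjectured that this observation never gains more than a constant factor. Our aim is to prove their conjecture.

We need some notation. Graphs are identified with their edge sets, and $e(\sF)$ is the number of edges of $\sF$. We write $N(\sF,\sH)$ for the number of unlabelled copies of $\sF$ in $\sH$, and $\mu_p(\sF):=N(\sF,K_n)p^{e(\sF)}$ for the expected number of copies in $\G(n,p)$.

\begin{dfn}
The \emph{subgraph expectation threshold} and the \emph{fractional expectation threshold} of $\sH$ are
\begin{align*}
\pE(\sH)&:=\min\{p:\ \mu_p(\sF)\ge 1/2 \text{ for all } \sF\subset \sH\},\\
\pE^*(\sH)&:=\min\{p:\ \mu_p(\sF)\ge N(\sF,\sH)/2 \text{ for all } \sF\subset \sH\}.
\end{align*}
\end{dfn}

Clearly $\pE\le\pE^*$, and Markov's inequality gives $\pE^*\le p_c$. Replacing $1/2$ by $1$ changes either quantity by a factor of at most two. Our main result is the conjectured converse of the first inequality.

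\begin{thm}\label{thm:graph}
There is a universal constant $L$ such that, for all $n$ and all nonempty $\sH\subset K_n$,
\[
\pE^*(\sH)\le L\,\pE(\sH).
\]
Equivalently, if $\mu_p(\sJ)\ge1/2$ for all $\sJ\subset\sH$, then
\begin{equation}\label{eq:count}
N(\sF,\sH)\le 2L^{e(\sF)}\mu_p(\sF)\qquad\text{for all } \sF\subset\sH.
\end{equation}
\end{thm}

The proof uses nothing about graphs except their symmetry, so we work in the following setting.

\begin{dfn}
Let $\Gamma$ be a group of permutations of a finite set $X$, and let $\cF$ be a nonempty $\Gamma$-invariant family of nonempty subsets of $X$. A \emph{cover} of $\cF$ is a family $\cC$ such that each $H\in\cF$ contains a member of $\cC$. A \emph{fractional cover} is a map $g:2^X\to[0,\infty)$ with $\sum_{S\subset H}g(S)\ge1$ for each $H\in\cF$. Set
\begin{align*}
q_\Gamma(\cF)&:=\max\Big\{p:\ \sum_{S\in\cC}p^{|S|}\le \tfrac12 \text{ for some $\Gamma$-invariant cover } \cC\Big\},\\
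q_f(\cF)&:=\max\Big\{p:\ \sum_{S}g(S)p^{|S|}\le \tfrac12 \text{ for some fractional cover } g\Big\}.
\end{align*}
\end{dfn}

\begin{thm}\label{thm:main}
There is a universal constant $L$ such that $q_f(\cF)\le L\,q_\Gamma(\cF)$ for all $X$, $\Gamma$, and $\cF$ as above.
\end{thm}

We have made no effort to optimize $L$.

\begin{rmk}\label{rmk:tal}
For the trivial group $q_\Gamma$ is the usual expectation threshold $q(\cF)$, and Theorem \ref{thm:main} is the statement conjectured by Talagrand \cite{Tal}. We claim no priority for that case (see Section \ref{sec:background}). It does not by itself give Theorem \ref{thm:graph}, because closing a cover under $\Gamma$ can multiply its cost by as much as $|\Gamma|$. Since $q_\Gamma(\cF)\le q(\cF)\le q_f(\cF)$, Theorem \ref{thm:main} shows that insisting on a symmetric cover never loses more than a constant factor in the density.
\end{rmk}

\begin{rmk}
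Let $\cF$ be increasing, let $p_c(\cF)$ be the density at which a binomial random subset of $X$ lies in $\cF$ with probability $1/2$, and let $\ell\ge2$ bound the sizes of the minimal members of $\cF$. Frankston, Kahn, Narayanan, and Park \cite{FKNP} proved that $p_c(\cF)\le Cq_f(\cF)\log\ell$ with $C$ universal. Hence
\[
p_c(\cF)\le CL\,q_\Gamma(\cF)\log \ell .
\]
Thus the threshold of \emph{every} nontrivial increasing graph property is determined, up to $O(\log \ell)$, by the expected counts of a list of unlabelled graphs. For the property of containing $\sH$ this recovers the theorem of \cite{OAI}.
\end{rmk}

\begin{rmk}
A uniformly random copy of $\sH$ in $K_n$ contains a given graph $\sF$ with probability $N(\sF,\sH)/N(\sF,K_n)$. By \eqref{eq:count} this is at most $(2L\pE(\sH))^{e(\sF)}$, so the random copy is $2L\pE(\sH)$-spread. Changing the group action gives the same conclusion, and Theorem \ref{thm:graph}, for digraphs and for hypergraphs, with a constant independent of the uniformity.
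\end{rmk}

\subsection{Background and related results}\label{sec:background}
The bound $p_c(\cF)=O(q(\cF)\log\ell)$, also proposed in \cite{KK}, was proved by Park and Pham \cite{PP1}. Its fractional form \cite{FKNP} came earlier and built on the work of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ}. For a graph $\sH$ the fractional form bounds $p_c(\sH)$ by $\pE^*(\sH)$ times a logarithm, as made explicit by Mossel, Niles-Weed, Sun, and Zadik \cite{MNSZ1}. None of these results involves $\pE(\sH)$.

Dubroff, Kahn, and Park \cite{DKP1} showed that $\pE^*(\sH)=O(\pE(\sH)\log^2n)$. In \cite{DKP2} they proved bounds of the form \eqref{eq:count} when $\sF$ is a clique, a cycle, or a tree of bounded degree. The theorem of \cite{OAI} states that $p_c(\sH)\le C\pE(\sH)(1+\log_2e(\sH))$, and so it bounds $\pE^*/\pE$ by a single logarithm. We know of no better bound valid for all $\sH$. That logarithm cannot be removed by passing through $p_c$, since $p_c/\pE$ has order $\log n$ for a perfect matching.

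Special cases of Talagrand's conjecture were proved in \cite{DK,FKP}. Pham \cite{Pham} rounded fractional covers supported on sets of size at most $t$ with a loss of $O(\log t)$. He attached a weight vector to each member of $\cF$ and applied a sharpened form of the selector process theorem of \cite{PP2}, and we use weights in the same way.

We also recall two ideas from preprints of 2026 whose texts we have not been able to consult. One is an announced proof of Talagrand's conjecture, without invariance, which combines a selector estimate at many densities with a first moment computation like the one in Section \ref{sec:proof-main}. The other is the use, for the second Kahn-Kalai conjecture, of nested subgraphs with spread extensions that are tested against a common random set. We do not claim either idea as new. Everything we need is proved below.

Let us describe the obstacle. If $e(\sF)$ is comparable to $e(\sH)$, then \eqref{eq:count} follows from $N(\sF,\sH)\le2^{e(\sH)}$. For smaller $\sF$, weigh each edge of $\sH$ by the share of the copies of $\sF$ that pass through it. These weights can range over many dyadic scales, and treating the scales separately multiplies the density by their number.

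Basak and Basu \cite{BB} removed a loss of a similar kind from the upper tail problem for regular graphs. There, following Harel, Mousset, and Samotij \cite{HMS}, one takes a union bound over \emph{cores}, which are graphs in which each edge lies in many copies of a fixed graph. The entropy of the cores is not always negligible. The key idea of \cite{BB} is to weigh this entropy against the cost of the edges, scale by scale. Their chaining argument discards the entropically non-viable cores at each dyadic scale and passes the others to the next scale, with tolerances that sum to a constant. We use this scheme, though none of the estimates of \cite{BB}. The proof has two parts.

\begin{enumerate}
\item[(1)] We grow a core through the dyadic scales of the weights, with the entropy of a set measured by the size of its orbit. At each scale we discard the extensions that have too many elements for the weight they carry. These account for at most half of the total cost, and the others support a nearly spread measure. This is where the symmetry is handled.

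\item[(2)] We fit all the scales into the \emph{same} sequence of random sets, of increasing densities. Inserting one scale pushes some earlier elements into denser sets. Because the scales are geometrically separated, the weighted total of these displacements is bounded.
\end{enumerate}

\section{Preliminaries and proof outline}\label{sec:outline}

Fix $X$, $\Gamma$, and $q\in(0,1)$. For an integer $m\ge1$, which will be the number of scales, put
\[
Y:=X\times\{0,1,\ldots,m\},
\]
and let $\Gamma$ act on the first coordinate. For $y=(x,u)\in Y$ we call $u(y):=u$ the \emph{type} of $y$. For $S\subset Y$ let $\bar S$ be its projection to $X$, and set
\[
\|S\|:=\sum_{y\in S}2^{u(y)}\ \ge\ |S|.
\]
We call $S$ a \emph{typed set} if $|\bar S|=|S|$. Covers of families of subsets of $Y$ are defined as before. Logarithms are natural unless a base is shown, and $a_+:=\max\{a,0\}$.

An element that is chosen at scale $i$ with type $u$ will have weight at most $2^{u-i}$. Types are needed because the elements cannot simply be chosen in decreasing order of weight. Heavy elements with large orbits may determine many lighter ones, and must then be postponed. The type records the delay. The next definition requires a delayed element to be much better spread in return.

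\begin{dfn}[Nearly spread measure]\label{dfn:spread}
A probability measure $\nu$ on $2^Y$ is nearly spread if
\begin{equation}\label{eq:spread}
\sum_{A\supset S}\nu(A)\binom{|A|}{|S|}^{-1}\le(16q)^{|S|}\,2^{-\|S\|/2}\qquad\text{for all } S\subset Y.
\end{equation}
\end{dfn}

The binomial coefficient makes \eqref{eq:spread} weak enough to follow from a hypothesis on invariant covers alone. It remains strong enough to control a positive fraction of the elements of $A$, which suffices within one scale.

\begin{dfn}[Spread chain]\label{dfn:chain}
A spread chain is a random sequence $(A_1,\ldots,A_m)$ of pairwise disjoint subsets of $Y$ with the following properties.
\begin{enumerate}
\item[(A1)] For each $i$, the conditional law of $A_i$ given $A_1,\ldots,A_{i-1}$ is nearly spread.
\item[(A2)] With probability one, $\sum_{i=1}^m2^{-i}\|A_i\|\le9$.
\end{enumerate}
\end{dfn}

Suppose that $q>q_\Gamma(\cF)$. A fractional cover assigns a probability vector of weights to each member of $\cF$. We first find a spread chain that runs through the support of one of these vectors. We then couple the chain with independent random \emph{heights} $h(x)$, $x\in X$, such that $\P(h(x)=r)=O(r^2q)$ while the weighted mean of $\log h$ along the chain is $O(1)$. Consequently the fractional cover gives substantial mass to sets on which the geometric mean of the heights is bounded. A fixed set $S$ has this property with probability $O(q)^{|S|}$, so the fractional cover must be expensive at density $O(q)$.

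\subsection*{Outline of the rest of the paper}
Section \ref{sec:proof-main} states these two steps as Propositions \ref{prop:chain} and \ref{prop:couple} and deduces both theorems. Section \ref{sec:cores} defines cores and constructs the chain. Section \ref{sec:couple} constructs the coupling. Two lemmas that adapt standard arguments are proved in Appendix \ref{app}.

\section{Proofs of Theorems \ref{thm:graph} and \ref{thm:main}}\label{sec:proof-main}

\begin{prop}\label{prop:chain}
Let $\Lambda$ be a finite $\Gamma$-invariant set of probability vectors on $X$. Assume that $\sum_{S\in\cC}q^{|S|}>1/2$ for every $\Gamma$-invariant cover $\cC$ of $\{\supp\lambda:\lambda\in\Lambda\}$. Then, for some $m$, there are a spread chain $(A_1,\ldots,A_m)$ and a vector $\lambda\in\Lambda$, determined by the chain, with the following property: for each $x\in\supp\lambda$ there exist $i$ and $u$ such that
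\begin{equation}\label{eq:dominate}
(x,u)\in A_i\qquad\text{and}\qquad\lambda(x)\le2^{u-i}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:couple}
Every spread chain can be coupled with mutually independent positive integer valued random variables $h(x)$, $x\in X$, such that $\E [h(x)^{-4}]\le5q$ for all $x$, and
\[
\E\sum_{i=1}^m\sum_{(x,u)\in A_i}2^{u-i}\log h(x)\le C_0:=720 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} (assuming Propositions \ref{prop:chain} and \ref{prop:couple})]
Put $p:=q_f(\cF)$ and $C_1:=5\exp(16C_0)$. Note that $q_\Gamma(\cF)<1$. It is enough to prove that $p\le4C_1q$ for every $q\in(q_\Gamma(\cF),1)$, and we may assume that $C_1q\le p$.

Let $g$ be a fractional cover with $\sum_Sg(S)p^{|S|}\le1/2$. After averaging over $\Gamma$ we may take $g$ to be invariant. Since $g(\emptyset)\le1/2$, every $H\in\cF$ satisfies
\[
g_H:=\sum_{\emptyset\ne S\subset H}g(S)\ge\frac12 .
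\]
Define a probability vector, with support contained in $H$, by
\[
\lambda_H(x):=\frac1{g_H}\sum_{S:\,x\in S\subset H}\frac{g(S)}{|S|}.
\]
The set $\Lambda:=\{\lambda_H:H\in\cF\}$ is invariant, and any cover of the supports is a cover of $\cF$. As $q>q_\Gamma(\cF)$, Proposition \ref{prop:chain} applies. Take its chain and its vector $\lambda$, together with the heights from Proposition \ref{prop:couple}. Since $\log h\ge0$, \eqref{eq:dominate} gives
\[
\E\sum_x\lambda(x)\log h(x)\le C_0.
\]
So, with probability at least $1/2$, some $H\in\cF$ satisfies
\[
\sum_{\emptyset\ne S\subset H}\frac{g(S)}{g_H}\cdot\frac1{|S|}\sum_{x\in S}\log h(x)=\sum_x\lambda_H(x)\log h(x)\le2C_0 .
\]
On this event, by Markov's inequality, the nonempty sets $S$ with $\sum_{x\in S}\log h(x)\le4C_0|S|$ have total $g$-mass at least $g_H/2\ge1/4$. Therefore
\[
Q:=\sum_{S\ne\emptyset}g(S)\prod_{x\in S}\frac{\exp(16C_0)}{h(x)^4}
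\]
has mean at least $1/8$. On the other hand, the heights are independent, so
\[
\E Q\le\sum_{S\ne\emptyset}g(S)(C_1q)^{|S|}\le\frac{C_1q}{p}\sum_{S\neq\emptyset}g(S)p^{|S|}\le\frac{C_1q}{2p}.
\]
Hence $p\le4C_1q$, and the theorem holds with $L=4C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Let $X$ be the edge set of $K_n$, let $\Gamma$ be induced by the permutations of the vertices, and let $\cF$ consist of the copies of $\sH$. An invariant cover contains every copy of some $\sJ\subset\sH$, possibly the empty graph. For $p>\pE(\sH)$ its cost is therefore at least $\mu_p(\sJ)>1/2$. Thus $q_\Gamma(\cF)\le\pE(\sH)$.

At $p=\pE^*(\sH)$ some nonempty $\sF\subset\sH$ has $\mu_p(\sF)=N(\sF,\sH)/2$. Giving weight $1/N(\sF,\sH)$ to each copy of $\sF$ in $K_n$ defines a fractional cover of cost $1/2$. Thus $\pE^*(\sH)\le q_f(\cF)\le L\pE(\sH)$, by Theorem \ref{thm:main}. Finally, \eqref{eq:count} follows from $N(\sF,\sH)\le2N(\sF,K_n)\pE^*(\sH)^{e(\sF)}$.
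\end{proof}

\section{Cores have nearly spread extensions}\label{sec:cores}

This section proves Proposition \ref{prop:chain}. We will often use the following observation. A member of a cover that lies in no set of the covered family is redundant, and if the family and the cover are invariant, then deleting all such members leaves an invariant cover.

\subsection{Definition of cores}
For $\lambda\in\Lambda$ and $x\in\supp\lambda$ let $\chi_\lambda(x):=\lfloor\log_2(1/\lambda(x))\rfloor\ge0$, so that
\begin{equation}\label{eq:round}
\lambda(x)\le2^{-\chi_\lambda(x)}\le2\lambda(x).
\end{equation}
Let $k$ be the largest of these integers, and fix $m>k$ with
\begin{equation}\label{eq:m}
4|X|(k+1)\,2^{-2^{m-k}}<1 .
\end{equation}
For $0\le i\le m$ we represent $\lambda$ at scale $i$ by the typed set
\[
\lambda^{[i]}:=\{(x,(i-\chi_\lambda(x))_+):\ x\in\supp\lambda\}.
\]
The map $\phi(x,u):=(x,(u-1)_+)$ commutes with $\Gamma$ and sends $\lambda^{[i+1]}$ to $\lambda^{[i]}$. For a typed set $S$,
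\begin{equation}\label{eq:phi}
|\phi(S)|=|S|\qquad\text{and}\qquad\|\phi(S)\|\ge\|S\|/2 .
\end{equation}

A \emph{history} of length $i\le m$ is a sequence $v=(A_1,\ldots,A_i)$ of typed sets, possibly empty, with pairwise disjoint projections. Let $\Gamma_v$ be the group of all $\gamma\in\Gamma$ with $\gamma A_j=A_j$ for every $j\le i$. We say that $\lambda$ \emph{fits} $v$ if $A_j\subset\lambda^{[j]}$ for every $j\le i$. The possible remainders, seen at scale $l$, form the $\Gamma_v$-invariant family
\[
\cL_l(v):=\Big\{\{(x,u)\in\lambda^{[l]}:\ x\notin\bar A_1\cup\cdots\cup\bar A_i\}:\ \lambda\in\Lambda\text{ fits }v\Big\}.
\]

A set will be charged the smaller of two prices. The first is discounted for heavy elements. The second is the probability $q^{|S|}$ times a penalty. For $S\subset Y$ and $b>0$ put
\[
w(S):=(4q)^{|S|}2^{-\|S\|},\qquad c_b(S):=\min\{w(S),\,b\,q^{|S|}\},
\]
and write $c_b(\cC):=\sum_{S\in\cC}c_b(S)$ for a family $\cC$. The penalty attached to $v$ is
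\begin{equation}\label{eq:b}
b_v:=2^{i+1}\prod_{j\le i}\frac{q^{|A_j|}}{w(A_j)},\qquad\text{so that}\qquad\log_2b_v=i+1+\sum_{j\le i}\big(\|A_j\|-2|A_j|\big).
\end{equation}

\begin{dfn}[Core]
A history $v$ of length $i$ is a core if $c_{b_v}(\cC)\ge1$ for every $\Gamma_v$-invariant cover $\cC$ of $\cL_i(v)$.
\end{dfn}

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] The history of length zero is a core.
\item[(b)] Every core $v$ has $b_v\ge1$.
\item[(c)] If $v$ is a core of length $m$, then $\emptyset\in\cL_m(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Here $b_v=2$ and $\Gamma_v=\Gamma$. Let $\cC$ be an invariant cover of $\cL_0(v)$ without redundant members, so that only type zero occurs in it. If $\emptyset\in\cC$, then $c_2(\cC)\ge c_2(\emptyset)=1$. Otherwise each $S\in\cC$ has $w(S)=(2q)^{|S|}\ge2q^{|S|}$. Then $c_2(\cC)=2\sum_{S\in\cC}q^{|S|}>1$, by the hypothesis of Proposition \ref{prop:chain}.

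(b) The family $\{\emptyset\}$ is an invariant cover, and its cost is $\min\{1,b_v\}$.

(c) If $\emptyset\notin\cL_m(v)$, then the singletons $\{(x,u)\}$ with $x\in X$ and $m-k\le u\le m$ form an invariant cover. By \eqref{eq:m} its cost is less than one.
\end{proof}

\subsection{The chaining step}
The next lemma passes from one scale to the next. Set
\[
\widetilde w(S):=(4q)^{|S|}2^{-\|S\|/2}.
\]

\begin{lem}\label{lem:step}
Let $v$ be a core of length $i<m$. There is a $\Gamma_v$-invariant family $\cG$ of typed sets such that
\begin{enumerate}
\item[(a)] the history $(v,A)$ is a core for every $A\in\cG$;
\item[(b)] $\sum_{S\in\cD}\widetilde w(S)\ge1/2$ for every $\Gamma_v$-invariant cover $\cD$ of $\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $b:=b_v$. Among the $\Gamma_v$-invariant covers of $\cL_{i+1}(v)$ choose $\cC$ minimizing $c_{2b}(\cC)$. It has no redundant members, and comparison with $\{\emptyset\}$ gives $c_{2b}(\cC)\le1$. Split it as
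\[
\cG:=\{A\in\cC:\ w(A)\le2b\,q^{|A|}\},\qquad\cT:=\cC\setminus\cG .
\]
Both parts are $\Gamma_v$-invariant. The members of $\cT$ are the non-viable extensions that we discard. They satisfy
\begin{equation}\label{eq:discard}
b\sum_{S\in\cT}q^{|S|}=\frac12c_{2b}(\cT)\le\frac12 .
\end{equation}

To prove (a), fix $A\in\cG$. It lies in a member of $\cL_{i+1}(v)$, so $v':=(v,A)$ is a history. The group $\Gamma_{v'}$ is the stabilizer of $A$ in $\Gamma_v$, and
\[
\cL_{i+1}(v')=\{M\setminus A:\ A\subset M\in\cL_{i+1}(v)\},\qquad b_{v'}=\frac{2b\,q^{|A|}}{w(A)} .
\]
The second identity shows that
\begin{equation}\label{eq:factor}
c_{2b}(A\cup S)=w(A)\,c_{b_{v'}}(S)\qquad\text{whenever } S\cap A=\emptyset .
\end{equation}
Suppose that $v'$ is not a core. Then $\cL_{i+1}(v')$ has a $\Gamma_{v'}$-invariant cover $\cD$, without redundant members, such that $c_{b_{v'}}(\cD)<1$. In $\cC$ replace the orbit $\Gamma_vA$ by
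\[
\cD':=\{\gamma(A\cup S):\ \gamma\in\Gamma_v,\ S\in\cD\}.
\]
The new family is $\Gamma_v$-invariant. It is still a cover: if $\gamma A\subset M\in\cL_{i+1}(v)$, then $\gamma^{-1}M\setminus A$ contains some $S\in\cD$, and so $M\supset\gamma(A\cup S)$. Since $\cD$ is invariant under the stabilizer of $A$, the family $\cD'$ is a union of $|\Gamma_vA|$ translates of $\{A\cup S:S\in\cD\}$. By \eqref{eq:factor},
\[
c_{2b}(\cD')\le|\Gamma_vA|\,w(A)\,c_{b_{v'}}(\cD)<|\Gamma_vA|\,w(A)=c_{2b}(\Gamma_vA),
\]
where the equality holds because $A\in\cG$. This contradicts the choice of $\cC$.

To prove (b), let $\cD$ be a $\Gamma_v$-invariant cover of $\cG$, which we may assume has no redundant members. Then $\cD\cup\cT$ covers $\cL_{i+1}(v)$, so its image under $\phi$ is a $\Gamma_v$-invariant cover of $\cL_i(v)$. As $v$ is a core, \eqref{eq:phi} and \eqref{eq:discard} give
\[
1\le\sum_{S\in\cD}w(\phi(S))+b\sum_{S\in\cT}q^{|S|}\le\sum_{S\in\cD}\widetilde w(S)+\frac12 .\qedhere
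\]
\end{proof}

Property (b) is converted into a measure by duality. The proof is in Appendix \ref{app}.

\begin{lem}\label{lem:dual}
Let $\Gamma'$ be a subgroup of $\Gamma$ and let $\cG\subset2^Y$ be $\Gamma'$-invariant. If $\sum_{S\in\cD}\widetilde w(S)\ge1/2$ for every $\Gamma'$-invariant cover $\cD$ of $\cG$, then $\cG$ supports a nearly spread measure.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
By Lemmas \ref{lem:step} and \ref{lem:dual}, each core $v$ of length less than $m$ has a nearly spread measure $\nu_v$ supported on sets $A$ for which $(v,A)$ is a core. Start from the history of length zero, and draw $A_i$ from $\nu_{(A_1,\ldots,A_{i-1})}$ for $i=1,\ldots,m$. Then (A1) holds, the sets are disjoint, and every initial segment is a core.

By Lemma \ref{lem:basic}(c), some $\lambda\in\Lambda$ fits $(A_1,\ldots,A_m)$ and has support $\bar A_1\cup\cdots\cup\bar A_m$. Select one by a fixed rule. If $(x,u)\in A_i$, then $u=(i-\chi_\lambda(x))_+$, and therefore
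\[
2^{-\chi_\lambda(x)}\le2^{u-i}\qquad\text{and}\qquad2^u-1\le2^{i-\chi_\lambda(x)} .
\]
The first inequality and \eqref{eq:round} give \eqref{eq:dominate}.

It remains to check (A2). Put $\omega_j:=2^{-j}(\|A_j\|-|A_j|)\ge0$. The second inequality and \eqref{eq:round} give $\sum_j\omega_j\le2$. Lemma \ref{lem:basic}(b) and \eqref{eq:b} yield
\[
|A_i|\le\sum_{j\le i}|A_j|\le i+1+\sum_{j\le i}2^j\omega_j .
\]
Consequently
\[
\sum_i2^{-i}\|A_i\|=\sum_i\omega_i+\sum_i2^{-i}|A_i|\le2+\sum_{i\ge1}(i+1)2^{-i}+2\sum_j\omega_j\le9 .\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:couple}}\label{sec:couple}

The group plays no part in this section. Put $R:=\lfloor q^{-1/2}\rfloor$. For $1\le r\le R$ let $\eta_r$ be the law of the random subset of $Y$ that contains each $y$ independently with probability
\[
\pi_r(y):=r^2q\,2^{-2^{u(y)}/4}<1 .
\]

\subsection{One exchange}
Let $\nu$ be a probability measure on $2^Y$, and let $(W,A)$ have law $\eta_r\otimes\nu$. The \emph{$(r,\nu)$-exchange} replaces $(W,A)$ by a fresh sample $(W',A')$ from the conditional law of $(W,A)$ given the union $W\cup A$. Thus $(W',A')$ again has law $\eta_r\otimes\nu$, and $W'\cup A'=W\cup A$. The next lemma says that, for large $r$, most of $A$ is absorbed into $W'$.

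\begin{lem}\label{lem:exchange}
If $\nu$ is nearly spread, then $\E\|A\cap A'\|\le\dfrac{47}{r}\,\E|A|$.
\end{lem}

This is a weighted form of the planting argument of \cite{MNSZ2}. It is proved in Appendix \ref{app}.

\subsection{Inserting all scales}
A \emph{stack} is a sequence $\mathbf W=(W_1,\ldots,W_R)$ with law $\eta_1\otimes\cdots\otimes\eta_R$. The \emph{height} of $y\in Y$ in $\mathbf W$ is the least $r$ with $y\in W_r$, or $R+1$ if there is none.

\begin{proof}[Proof of Proposition \ref{prop:couple}]
\emph{Step 1: the coupling.} We construct stacks $\mathbf W^m,\mathbf W^{m-1},\ldots,\mathbf W^0$ such that $\mathbf W^i$ is independent of $(A_1,\ldots,A_i)$. Take $\mathbf W^m$ independent of the whole chain.

Suppose that $\mathbf W^i$ has been constructed. Let $\nu$ be the conditional law of $A_i$ given $v:=(A_1,\ldots,A_{i-1})$. Set $B_0^i:=A_i$. For $r=1,\ldots,R$ in turn, apply the $(r,\nu)$-exchange to $(W^i_r,B^i_{r-1})$, using fresh randomness, and call the result $(W_r^{i-1},B^i_r)$. In particular,
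\begin{equation}\label{eq:union}
W_r^i\cup B^i_{r-1}=W_r^{i-1}\cup B^i_r .
\end{equation}
We claim that, conditionally on $v$, for each $0\le r\le R$ the sets
\[
W_1^{i-1},\ldots,W_r^{i-1},\quad B^i_r,\quad W_{r+1}^i,\ldots,W_R^i
\]
are independent with laws $\eta_1,\ldots,\eta_r,\nu,\eta_{r+1},\ldots,\eta_R$. For $r=0$ this is the assumption on $\mathbf W^i$. Each exchange acts on two of these sets and preserves their joint law, so the claim follows by induction.

Taking $r=R$ shows that $\mathbf W^{i-1}$ is a stack independent of $v$, as required. The claim, (A1), and Lemma \ref{lem:exchange} also give
\begin{equation}\label{eq:means}
\E\|B^i_r\|=\E\|A_i\|,\qquad\E\|B^i_{r-1}\cap B^i_r\|\le\frac{47}r\,\E\|A_i\| .
\end{equation}

Let $h_i(y)$ be the height of $y$ in $\mathbf W^i$, and define $h(x):=\min_uh_0(x,u)$. Since $\mathbf W^0$ is a stack, the variables $h(x)$ are mutually independent. As $\sum_{u\ge0}2^{-2^u/4}<3$, we have $\P(h(x)=r)\le3r^2q$ for $r\le R$. This also holds for $r=R+1$, because $(R+1)^2q>1$. Hence
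\[
\E[h(x)^{-4}]\le3q\sum_{r\ge1}r^{-2}\le5q .
\]
Now put
\[
\Phi_i:=\sum_{j>i}\sum_{y\in A_j}2^{u(y)-j}\log h_i(y).
\]
We have $\Phi_m=0$, and it remains to show that $\E\Phi_0\le720$.

\medskip
\emph{Step 2: the effect of one insertion.} Fix $i\ge1$ and $y\in A_j$ with $j\ge i$. Let $s:=1$ if $j=i$, and $s:=h_i(y)$ if $j>i$. The contribution of $y$ to $\Phi_{i-1}-\Phi_i$ is $2^{u(y)-j}\log(h_{i-1}(y)/s)$.

Suppose that this is positive. Then $s\le R$ and $y\in W_s^i\cup B^i_{s-1}$. For $s\le r<h_{i-1}(y)$ we have $y\notin W_r^{i-1}$, so \eqref{eq:union} shows inductively that $y\in B^i_r$. Moreover,
\[
\log\frac{h_{i-1}(y)}{s}\le\sum_{s\le r<h_{i-1}(y)}\frac1r .
\]
Every $r$ in this sum satisfies $y\in B^i_{r-1}\cap B^i_r$, except possibly $r=s$ when $j>i$. The sets $A_j$ are disjoint and $2^{-j}\le2^{-i}$, so summing over $y$ gives
\begin{equation}\label{eq:increment}
\Phi_{i-1}-\Phi_i\le2^{-i}\sum_{r=1}^R\frac{\|B^i_{r-1}\cap B^i_r\|}{r}+T_i,
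\end{equation}
where
\[
T_i:=\sum_{j>i}\sum_{r=1}^R\ \sum_{y\in A_j\cap B^i_r:\ h_i(y)=r}\frac{2^{u(y)-j}}{r}
\]
collects the exceptional terms.

\medskip
\emph{Step 3: summing over the scales.} In each term of $T_i$ use
\[
\frac1r\le\frac12\Big(2^{-(j-i)/2}+\frac{2^{(j-i)/2}}{r^2}\Big).
\]
Each $y$ appears in $T_i$ at most once, and $2^{-j}2^{(j-i)/2}\le2^{-i}$. Therefore
\[
T_i\le\frac12\sum_{j>i}2^{-(j-i)/2}\,2^{-j}\|A_j\|+\frac12\,2^{-i}\sum_{r=1}^R\frac{\|B^i_r\|}{r^2}.
\]
Insert this in \eqref{eq:increment}, take expectations using \eqref{eq:means}, and sum over $i$. Since $\sum_{d\ge1}2^{-d/2}=1+\sqrt2$, we obtain
\[
\E\Phi_0\le\Big(\frac{95}{2}\sum_{r\ge1}\frac1{r^2}+\frac{1+\sqrt2}{2}\Big)\sum_{i=1}^m2^{-i}\,\E\|A_i\|\le80\cdot9=720,
\]
where the last inequality uses (A2).
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:dual} and \ref{lem:exchange}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
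The family $\cG$ is nonempty, for otherwise the empty family would cover it. For $A\in\cG$ and nonempty $S\subset Y$ put
\[
\beta(A,S):=2^{-|S|}\binom{|A|}{|S|}^{-1}\quad\text{if } S\subset A,\qquad\beta(A,S):=0\quad\text{otherwise}.
\]
Then $\sum_S\beta(A,S)\le1$ for every $A$. By the minimax theorem,
\[
V:=\min_\nu\max_S\sum_{A}\nu(A)\frac{\beta(A,S)}{\widetilde w(S)}=\max_\rho\min_{A}\sum_S\rho(S)\frac{\beta(A,S)}{\widetilde w(S)},
\]
where $\nu$ and $\rho$ range over probability measures on $\cG$ and on the nonempty subsets of $Y$, respectively. The payoff is $\Gamma'$-invariant, so by averaging we may take an optimal $\rho$ to be $\Gamma'$-invariant.

Suppose that $V>2$. Then every $A\in\cG$ contains a set $S$ with $\rho(S)>2\widetilde w(S)$. The sets satisfying this inequality form a $\Gamma'$-invariant cover of $\cG$ with total $\widetilde w$-cost less than $1/2$, contrary to the hypothesis.

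So $V\le2$, and an optimal $\nu$ satisfies
\[
\sum_{A\supset S}\nu(A)\binom{|A|}{|S|}^{-1}\le2^{|S|+1}\widetilde w(S)\le(16q)^{|S|}2^{-\|S\|/2}
\]
for all nonempty $S$. For $S=\emptyset$ both sides of \eqref{eq:spread} equal one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exchange}]
Write $Z:=W\cup A$ and
\[
\pi(S):=\prod_{y\in S}\pi_r(y)=(r^2q)^{|S|}2^{-\|S\|/4}.
\]
Given $A$, the law of $Z$ has density $\mathbf 1\{A\subset z\}/\pi(A)$ with respect to $\eta_r$. Hence the unconditional density of $Z$ is
\[
D(z):=\sum_{B\subset z}\frac{\nu(B)}{\pi(B)}.
\]
By Jensen's inequality $\E\log D(Z)=\sum_z\eta_r(z)D(z)\log D(z)\ge0$. By Bayes' rule,
\[
\P(A'=B\mid W,A)=\frac{\nu(B)\,\mathbf 1\{B\subset Z\}}{\pi(B)\,D(Z)} .
\]
Since $\P(B\subset Z\mid A)=\pi(B\setminus A)$, it follows that for any function $f\ge0$,
\begin{equation}\label{eq:plant}
\E[f(A,A')D(Z)]=\sum_{A,B}\nu(A)\nu(B)\frac{f(A,B)}{\pi(A\cap B)} .
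\end{equation}

Take $\vep:=4/r$ and $f(A,B):=2^{\|A\cap B\|/4}\exp(-\vep|A|-\vep|B|)$. We have $\binom{t}{s}\vep^s\le(1+\vep)^t\le\exp(\vep t)$ for $0\le s\le t$. So \eqref{eq:spread} gives, for every $S\subset Y$,
\[
\frac{2^{\|S\|/4}}{\pi(S)}\sum_{B\supset S}\nu(B)\exp(-\vep|B|)\le\frac{2^{\|S\|/2}}{(r^2q)^{|S|}}\cdot\vep^{-|S|}(16q)^{|S|}2^{-\|S\|/2}=\vep^{|S|}.
\]
Grouping the terms of \eqref{eq:plant} according to $S=A\cap B$, we find that
\[
\E[f(A,A')D(Z)]\le\sum_A\nu(A)\exp(-\vep|A|)\sum_{S\subset A}\vep^{|S|}\le1 .
\]
Jensen's inequality now yields $\E\log f(A,A')\le-\E\log D(Z)\le0$. As $A'$ and $A$ have the same law, this reads
\[
\frac{\log2}{4}\,\E\|A\cap A'\|\le\frac8r\,\E|A| .
\]
The lemma follows because $32/\log2<47$.
\end{proof}

\end{document}
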